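\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\cstar}{$\mathrm{C}^*$}
\newcommand{\bC}{\mathbb C}
\newcommand{\bN}{\mathbb N}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\kc}{\mathfrak c}
\newcommand{\cB}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\ZFC}{\ensuremath{\mathsf{ZFC}}}
\newcommand{\CH}{\ensuremath{\mathsf{CH}}}
\newcommand{\SCH}{\ensuremath{\mathsf{SCH}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\cf}{cf}

\newtheorem{theo}{Theorem}[section]
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{quest}[theo]{Question}

\begin{document}

\title{What fits inside a counterexample to Naimark's problem?}
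\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 46L05, 46L30. Secondary: 03E75.}
\keywords{Naimark's problem, Glimm's dichotomy, pure states, nuclear \cstar-algebras, opposite algebra}

\begin{abstract}
Counterexamples to Naimark's problem were first constructed from diamond principles, and recently in \ZFC. We prove in \ZFC{} that every \cstar-algebra embeds into a unital counterexample, and that every nuclear \cstar-algebra embeds into a nuclear one. More precisely, if $1\leq\kappa\leq\lambda=\lambda^{\aleph_0}$, then a \cstar-algebra embeds into a simple, unital \cstar-algebra of density character $\lambda$ with exactly $\kappa$ irreducible representations if and only if it has density character at most $\lambda$ and at most $\lambda$ irreducible representations. Under the Singular Cardinal Hypothesis, the infinite cardinals with $\lambda^{\aleph_0}=\lambda$ are exactly the dimensions of the irreducible representations of unital counterexamples. We also construct in \ZFC{} a simple, nuclear \cstar-algebra that is not isomorphic to its opposite. The main tool is an embedding of an arbitrary \cstar-algebra into a simple one in which every pure state is determined by a single element.
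\end{abstract}

\maketitle

\section{Introduction}

Count irreducible representations up to unitary equivalence. By Glimm's theorem \cite{Glimm}, a separable, simple \cstar-algebra then has either one of them, in which case it is an algebra of compact operators, or $\kc=2^{\aleph_0}$ of them. Naimark asked whether every \cstar-algebra with only one irreducible representation is an algebra of compact operators. An algebra for which this fails is a \emph{counterexample to Naimark's problem}.

Akemann and Weaver \cite{AW} obtained the first counterexample from Jensen's $\diamondsuit_{\aleph_1}$. From the same axiom, Farah and Hirshberg \cite{FH} obtained simple, nuclear algebras that have any prescribed countable number of irreducible representations and are not isomorphic to their opposites, and Vaccaro \cite{Vac} prescribed the trace simplex. Calder\'on and Farah \cite[Theorems~5.4 and~7.1]{CF} weakened the axiom to $\diamondsuit^{\mathsf{Cohen}}+\CH$. For finite $m\geq0$ and $n\geq1$, they constructed a simple algebra with exactly $m$ irreducible representations on separable spaces and $n$ on non-separable spaces.

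In September 2026 Tanaka \cite{Tan} constructed a counterexample in \ZFC, and a different \ZFC{} construction was given by OpenAI \cite{OAI}. Both algebras have a faithful trace. The first has density character $\kc$, and the second is generated by at most $\kc^+$ elements. We show that counterexamples, and failures of Glimm's dichotomy of every size, occur above every \cstar-algebra. All our results are theorems of \ZFC{} unless a further hypothesis is stated.

\begin{theoalph}\label{T.A}
Let $\lambda$ be an infinite cardinal with $\lambda^{\aleph_0}=\lambda$, and let $1\leq\kappa\leq\lambda$. The following are equivalent for a unital \cstar-algebra $D$.
\begin{enumerate}
\item $D$ has density character at most $\lambda$ and at most $\lambda$ irreducible representations.
\item $D$ is a unital subalgebra of a simple \cstar-algebra $A$ of density character $\lambda$ with exactly $\kappa$ irreducible representations.
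\end{enumerate}
If these conditions hold and $D$ is nuclear, then $A$ can be chosen nuclear.

In particular, every \cstar-algebra embeds into a unital counterexample to Naimark's problem, and every nuclear \cstar-algebra embeds into a nuclear one.
\end{theoalph}

This follows from Theorem~\ref{T.main}, which also prescribes the dimensions of the representations. The next theorem removes the extra axioms from the Calder\'on--Farah result on separable representations, and extends it to all $m,n\leq\kc$.

\begin{theoalph}\label{T.B}
Let $m,n\leq\kc$ be cardinals. There is a simple, unital, infinite-dimensional \cstar-algebra with exactly $m$ irreducible representations on separable spaces and exactly $n$ on non-separable spaces if and only if $n\geq1$ or $m=\kc$. It can be chosen nuclear, separably represented, of density character at most $\kc$, and with any prescribed nonempty metrizable Choquet simplex as its trace simplex.
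\end{theoalph}

The condition on $\lambda$ in Theorem~\ref{T.A} reflects a real obstruction. We write \SCH{} for the Singular Cardinal Hypothesis.

\begin{theoalph}\label{T.C}
Let $\lambda$ be an infinite cardinal. If $\lambda^{\aleph_0}=\lambda$, then some nuclear, unital counterexample to Naimark's problem acts irreducibly on a space of dimension~$\lambda$. Conversely, suppose that some unital counterexample acts irreducibly on a space of dimension $\lambda$. Then $\lambda$ is neither $\aleph_\omega$ nor a strong limit cardinal of countable cofinality, and \SCH{} implies $\lambda^{\aleph_0}=\lambda$.
\end{theoalph}

Farah and Hirshberg \cite[\S1]{FH} asked whether \ZFC{} suffices to produce a simple, nuclear \cstar-algebra that is not isomorphic to its opposite. In \cite[\S8]{CF} this was left open even under $\diamondsuit^{\mathsf{Cohen}}+\CH$.

\begin{theoalph}\label{T.D}
There is a nuclear, unital counterexample to Naimark's problem that is not isomorphic to its opposite algebra and has only inner automorphisms.
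\end{theoalph}

The proofs use two constructions. The first (\S\ref{S.glue}) merges the irreducible representations of a simple algebra along any given partition and creates no new ones. It is a generalization of Tanaka's construction, which treats the CAR algebra and the partition with one piece. The idea of completing partial isometries by rank-one operators in the atomic representation is his, and so is the reason why no new representation appears. We add a back-and-forth argument, which replaces the Kishimoto--Ozawa--Sakai theorem \cite{KOS} and needs neither separability nor projections. We also describe the bidual, which gives nuclearity.

This construction requires every pure state to be determined by countably many elements, and many algebras (such as $\ell_\infty/c_0$) have no such pure state. The second construction (\S\ref{S.wander}) removes this obstacle and is the main new ingredient. It embeds an arbitrary algebra into a simple one in which all pure states are so determined. Countable determination of pure states was established for reduced free group algebras in \cite{AWW}. Its use for Naimark's problem is suggested in \cite[\S8]{CF}, and it is central to \cite{OAI}. In those works the states have unique extensions. Here we split the pure states of the given algebra instead.

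\section{Preliminaries and notation}

Our references are \cite{Bla} and \cite{Ped} for operator algebras and \cite{Jech} for set theory. From now on algebras, inclusions and representations are unital, with the exception of hereditary subalgebras and where we say otherwise.

\subsection{Representations}
We write $\widehat B$ for the set of equivalence classes of irreducible representations of $B$, and $\dens B$ for its density character. An irreducible representation has dimension at most $\dens B$. States and representations are extended normally to $B^{**}$ without change of notation. If $B\subseteq A$, then $B^{**}\subseteq A^{**}$. Spectral projections in $B^{**}$ are denoted $\one_S(a)$. We will use the following consequence of Dini's theorem. If $(c_n)$ is a decreasing sequence of positive contractions in $B$ with infimum $p\in B^{**}$, then
\begin{equation}\label{Eq.Dini}
b\in B\text{ and }bp=0\quad\text{imply}\quad\|bc_n\|\to0.
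\end{equation}

\subsection{Pure states}\label{S.pure}
Let $\varphi$ be a pure state of $B$ with GNS triple $(\pi_\varphi,H_\varphi,\xi_\varphi)$. Its support $p_\varphi$ is a minimal projection of $B^{**}$. Put
\[
q_\varphi:=1-p_\varphi,\qquad R_\varphi:=\{r\in B:p_\varphi r=0\}.
\]
Then $R_\varphi$ is a closed right ideal, $\ker\varphi=R_\varphi+R_\varphi^*$, and $q_\varphi$ is the supremum of an increasing net of positive contractions in $R_\varphi$ (see \cite[\S\S3.11, 3.13]{Ped}). Let $z_\varphi$ be the central support of $p_\varphi$, so that $z_\varphi B^{**}\cong\cB(H_\varphi)$. If $\sigma$ represents $B$ on $K$, then $\pi_\varphi(b)\xi_\varphi\otimes\eta\mapsto\sigma(b)\eta$ is a unitary from $H_\varphi\otimes\sigma(p_\varphi)K$ onto $\sigma(z_\varphi)K$.

A \emph{transversal} for $B$ is a set $X$ containing exactly one pure state from each unitary equivalence class. The projections $z_x$, for $x\in X$, are orthogonal, and their sum $z$ is the supremum of all minimal projections of $B^{**}$. No irreducible representation annihilates $z$.

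\subsection{Peak states}
A positive contraction $a\in B$ \emph{peaks at} $\varphi$ if $\varphi$ is the only state with value $1$ at $a$. We then call $\varphi$ a \emph{peak state}. It is pure, $p_\varphi=\one_{\{1\}}(a)$, and $R_\varphi=\overline{(1-a)B}$ by \eqref{Eq.Dini}. A state unitarily equivalent to a peak state is a peak state. The following lemma is standard; for separable algebras see also \cite[Corollary~2.8]{CT}.

\begin{lem}\label{L.peak}
Suppose that $\varphi$ is pure, $S\subseteq B$ is countable, and no other state agrees with $\varphi$ on $S$. Then $\varphi$ is a peak state. In particular, all pure states of a separable \cstar-algebra are peak states.
\end{lem}

\begin{proof}
Choose contractions $r_n\in R_\varphi$, for $n\geq1$, so that $b-\varphi(b)1$ lies in the span of the $r_n$ and $r_n^*$ for every $b\in S$. Put $a:=1-\sum_n2^{-n}r_nr_n^*$. Then $\varphi(a)=1$. A state with value $1$ at $a$ vanishes on all $r_n$, so it agrees with $\varphi$ on $S$.
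\end{proof}

\subsection{Hereditary subalgebras}
If $E$ is a hereditary subalgebra of $B$, then $[E]\in B^{**}$ denotes the unit of $E^{**}$. If $\pi$ is irreducible on $H$ and $\pi(E)\neq0$, then $\pi(E)$ acts irreducibly on $\pi([E])H$, and Kadison's transitivity theorem applies to it.

\subsection{Nuclearity}
By theorems of Connes and Choi--Effros, $B$ is nuclear if and only if $B^{**}$ is injective. Separability is not needed here (see \cite[\S\S IV.2, IV.3.1]{Bla}). Type I von Neumann algebras are injective, and so is the weak closure of a nuclear \cstar-algebra in any representation. Injectivity passes to products, corners and amplifications. Hence it passes from $eMe$ to $M$ when $e$ has central support $1$.

\subsection{A lower bound}
The next lemma is proved by the argument of \cite[Proposition~7.2]{CF}.

\begin{lem}\label{L.lower}
If $A$ is simple and infinite-dimensional, then $\sum_{\pi\in\widehat A}\dim\pi\geq\kc$.
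\end{lem}

\begin{proof}
Being unital, $A$ is not of type I. So it has a subalgebra with the CAR algebra as a quotient (\cite[\S6.7]{Ped}), and hence a self-adjoint element $a$ whose spectrum has cardinality $\kc$. Since pure states extend, every point of this spectrum is an eigenvalue of $a$ in some irreducible representation. Eigenvectors for distinct eigenvalues are orthogonal.
\end{proof}

\section{Merging irreducible representations}\label{S.glue}

\begin{defin}
Let $\varphi$ and $\psi$ be pure states of $B$. A \emph{link} from $\varphi$ to $\psi$ is an element $w\in B^{**}$ such that $w^*w=q_\varphi$, $ww^*=q_\psi$, and $wR_\varphi=R_\psi$.
\end{defin}

Thus a link is an equivalence of the open projections $q_\varphi$ and $q_\psi$ in the sense of Peligrad and Zsid\'o \cite{PZ}.

\begin{lem}\label{L.move}
Let $B$ be simple, $\varphi$ a pure state, and $E$ a hereditary subalgebra with $p_\varphi\leq[E]$.
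\begin{enumerate}
\item If $a$ is a positive contraction, $\varphi(a)=1$ and $\e>0$, then some hereditary $E'\subseteq E$ satisfies $p_\varphi\leq[E']$ and $\|[E'](1-a)\|\leq\e$.
\item If $E'\subseteq E$ is hereditary and nonzero, then some unitary $v\in1+E$ satisfies $vp_\varphi v^*\leq[E']$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By transitivity there is a positive contraction $d\in E$ with $\varphi(d)=1$. Let $c:=dad$, fix $0<\delta<1$ with $2\sqrt\delta\leq\e$, and let $E'$ be the hereditary subalgebra generated by $(c-1+\delta)_+$. Then $E'\subseteq E$, and $p_\varphi\leq[E']$ because $\varphi(c)=1$. In the universal representation, a unit vector $\zeta$ in the range of $[E']$ satisfies $(c\zeta|\zeta)\geq1-\delta$. Since $c\leq d^2$,
\[
\|\zeta-d\zeta\|^2\leq((1-d^2)\zeta|\zeta)\leq\delta,\qquad
\|(1-a)d\zeta\|^2\leq((d^2-c)\zeta|\zeta)\leq\delta.
\]
Hence $\|(1-a)\zeta\|\leq2\sqrt\delta$.

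(2) As $\pi_\varphi$ is faithful, there is a unit vector $\eta$ in the range of $\pi_\varphi([E'])$. By transitivity, some self-adjoint $h\in E$ satisfies $\pi_\varphi(e^{ih})\xi_\varphi=\eta$. Take $v:=e^{ih}$.
\end{proof}

\begin{prop}\label{P.link}
If $\varphi$ and $\psi$ are peak states of a simple \cstar-algebra $B$, then there is a link from $\varphi$ to $\psi$.
\end{prop}

\begin{proof}
Let $a$ peak at $\varphi$ and $b$ at $\psi$. We choose unitaries $u_n$ and hereditary subalgebras $E_n$ such that
\begin{enumerate}
\item[(a)] $p_\psi\leq[E_n]$ and $u_np_\varphi u_n^*\leq[E_n]$,
\item[(b)] $\|[E_n](1-b)\|\leq2^{-n}$ and $\|[E_n]u_n(1-a)\|\leq2^{-n}$,
\item[(c)] $u_{n+1}u_n^*\in1+E_n$.
\end{enumerate}
Start with $u_0:=1$ and $E_0:=B$. Given $u_n$ and $E_n$, apply the two parts of Lemma~\ref{L.move} alternately to find, in this order:
\begin{itemize}
\item $E'\subseteq E_n$ with $p_\psi\leq[E']$ and $\|[E'](1-b)\|\leq2^{-n-1}$;
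\item a unitary $v\in1+E_n$ such that $u:=vu_n$ satisfies $up_\varphi u^*\leq[E']$;
\item $E''\subseteq E'$ with $up_\varphi u^*\leq[E'']$ and $\|[E''](1-uau^*)\|\leq2^{-n-1}$;
\item a unitary $y\in1+E'$ with $yp_\psi y^*\leq[E'']$.
\end{itemize}
Then $u_{n+1}:=y^*u$ and $E_{n+1}:=y^*E''y\subseteq E'$ are as required.

By (b) and (c), both $(u_{n+1}-u_n)(1-a)$ and $(u_{n+1}-u_n)^*(1-b)$ have norm at most $2^{1-n}$. So the norm limits $Wr:=\lim_nu_nr$ and $W'r':=\lim_nu_n^*r'$ exist for all $r\in R_\varphi$ and $r'\in R_\psi$. By (a) and (b), $\|p_\psi u_n(1-a)\|\to0$ and $\|p_\varphi u_n^*(1-b)\|\to0$. Hence $W$ maps $R_\varphi$ into $R_\psi$ and $W'$ maps $R_\psi$ into $R_\varphi$. Since $\|u_n^*Wr-r\|=\|Wr-u_nr\|\to0$, and symmetrically for $W'$, these maps are mutually inverse.

In the universal representation on $K$, the span of $R_\varphi K$ is dense in $q_\varphi K$. Therefore $u_nq_\varphi$ converges strongly to a partial isometry $w$ with $w^*w=q_\varphi$ and $wr=Wr$ for $r\in R_\varphi$. Its range is the closed span of $R_\psi K$, which is $q_\psi K$.
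\end{proof}

Now let $B$ be simple and infinite-dimensional, and suppose that all its pure states are peak states. Fix a transversal $X$, a partition $X=\bigsqcup_{i\in I}X_i$ into nonempty sets, and points $o_i\in X_i$. For $x\in X_i$ fix a link $w_x$ from $o_i$ to $x$, with $w_{o_i}=q_{o_i}$. Put
\[
H^i:=\bigoplus_{x\in X_i}H_x,\qquad H:=\bigoplus_{i\in I}H^i,\qquad\pi:=\bigoplus_{x\in X}\pi_x,
\]
and identify $B$ with $\pi(B)$. The projection $\pi(p_x)$ has range $\bC\xi_x$. Hence, for $x\in X_i$,
\[
v_x:=\pi(w_x)+(\,\cdot\,|\xi_{o_i})\xi_x
\]
is a unitary on $H$, and $v_{o_i}=1$. Let $A:=\mathrm C^*(B,v_x:x\in X)$. Each $H^i$ is $A$-invariant, and we let $\Pi_i$ be the representation of $A$ on it. The case of the following theorem in which $B$ is the CAR algebra and $|I|=1$ is, apart from nuclearity, essentially the content of \cite{Tan}.

\begin{theo}\label{T.glue}
With this notation, the following hold.
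\begin{enumerate}
\item The $\Pi_i$, for $i\in I$, list $\widehat A$ without repetition.
\item Every pure state of $B$ has a unique extension to a state of $A$.
\item $A$ is simple, and $\dens A\leq\dens B+|X|$.
\item The projection $z=\sum_xz_x\in B^{**}$ is central in $A^{**}$, and
\[
zA^{**}\cong\prod_{i\in I}\cB(H^i),\qquad(1-z)A^{**}=(1-z)B^{**},\qquad(1-z)v_x=(1-z)w_x.
\]
\item If $B$ is nuclear, so is $A$. Restriction is an affine homeomorphism between the spaces of tracial states of $A$ and of $B$.
\end{enumerate}
\end{theo}

\begin{proof}
For $x\in X_i$ and $r\in R_{o_i}$ we have $v_xr=w_xr\in B$. Letting $r$ increase to $q_{o_i}$, we obtain in $A^{**}$
\begin{equation}\label{Eq.v}
v_x=w_x+v_xp_{o_i},\qquad v_xp_{o_i}v_x^*=p_x.
\end{equation}
Let $\sigma$ be any representation of $A$ on a space $K$, and put $K_i:=\sigma(p_{o_i})K$. By \eqref{Eq.v} and \S\ref{S.pure}, the formula
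\[
U(\pi_x(b)\xi_x\otimes\eta):=\sigma(bv_x)\eta\qquad(b\in B,\ x\in X_i,\ \eta\in K_i)
\]
defines a unitary $U\colon\bigoplus_iH^i\otimes K_i\to\sigma(z)K$ that intertwines the actions of $B$, and hence those of $B^{**}$. The operator $\sigma(v_xp_{o_i})$ sends $U(\xi_{o_i}\otimes\eta)$ to $U(\xi_x\otimes\eta)$ and vanishes on $K_i^\perp$. So \eqref{Eq.v} shows that $\sigma(z)$ commutes with $\sigma(v_x)$ and that
\begin{equation}\label{Eq.dec}
\sigma\cong\sigma_0\oplus\bigoplus_{i\in I}\Pi_i\otimes1_{K_i},
\end{equation}
where $\sigma_0$ acts on $\sigma(1-z)K$ and $\sigma_0(v_x)=\sigma_0(w_x)\in\sigma_0(B)''$.

(1) An operator on $H^i$ that commutes with $B$ is scalar on each $H_x$. If it commutes with the $v_x$ as well, these scalars agree. Thus $\Pi_i$ is irreducible. Distinct $\Pi_i$ are inequivalent, since their restrictions to $B$ are disjoint. If $\sigma$ is irreducible and is not equivalent to any $\Pi_i$, then $\sigma=\sigma_0$. Its restriction to $B$ is then irreducible and annihilates $z$, which is impossible.

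(2) It suffices to consider $x\in X_i$. If a state of $A$ extends $x$, then its GNS vector lies in the range of $p_x$, so it has the form $U(\xi_x\otimes\eta)$. The state is therefore the vector state of $\xi_x$ in $\Pi_i$.

(3) Let $J$ be a proper closed ideal of $A$. As $B$ is simple, it embeds into $A/J$, so $o_i$ extends to a state of $A$ that vanishes on $J$. By (2), $J\subseteq\ker\Pi_i$ for every $i$. Hence $J=0$. The bound on $\dens A$ is clear.

(4) Apply \eqref{Eq.dec} to the universal representation, and use (1).

(5) If $B^{**}$ is injective, then so is $A^{**}$, by (4). Every $H_x$ is infinite-dimensional, so tracial states of $A$ and of $B$ vanish on $z$. By (4), both correspond to the normal tracial states of $(1-z)B^{**}$.
\end{proof}

\section{A proof of Theorem~\ref{T.A}, part I: Wandering projections}\label{S.wander}

\begin{defin}
Let $D\neq\bC$ be a \cstar-algebra with a transversal $X$. A \emph{wandering extension} of $D$ is a \cstar-algebra $B$ generated by $D$ and unitaries $u_x$, for $x\in X$, such that
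\begin{equation}\label{Eq.wander}
r^*u_x^nr'=0\qquad\text{for all }x\in X,\ r,r'\in R_x,\ n\in\bZ\setminus\{0\}.
\end{equation}
\end{defin}

Throughout this section $R_x$, $p_x$, $q_x$, $z_x$ and $z$ refer to $D$. Condition \eqref{Eq.wander} says that the projections $u_x^nq_xu_x^{-n}$, for $n\in\bZ$, are pairwise orthogonal in $B^{**}$. They are nonzero because $D\neq\bC$.

\begin{theo}\label{T.wander}
Every \cstar-algebra $D\neq\bC$ has a simple wandering extension. If $B$ is any wandering extension of $D$, then
\begin{enumerate}
\item every pure state of $B$ is a peak state,
\item $|\widehat B|\geq|\widehat D|$, and
\item $B$ is nuclear if $D$ is.
\end{enumerate}
\end{theo}

The proof is a Wold decomposition, carried out with the word calculus familiar from Cuntz--Krieger algebras. In an irreducible representation, either every vector can be expanded into arbitrarily long words, or some $u_x$ has an eigenvector. In both cases countably many elements suffice to determine a vector state.

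\begin{lem}\label{L.exist}
$D$ has a simple wandering extension.
\end{lem}

\begin{proof}
Let $\theta$ be an infinite cardinal not less than $\sum_x\dim H_x$, and let $\rho$ be the direct sum of $\theta$ copies of $\bigoplus_x\pi_x$. This representation is faithful, and both $\rho(p_x)$ and $\rho(q_x)$ have rank $\theta$. Write the range of $\rho(p_x)$ as a direct sum of copies of the range of $\rho(q_x)$, indexed by $\bZ\setminus\{0\}$, and let $u_x$ be the resulting bilateral shift. Then $B_0:=\mathrm C^*(\rho(D),u_x:x\in X)$ is a wandering extension.

Let $B$ be the quotient of $B_0$ by a maximal ideal. We only need to check that $D\to B$ is injective. Represent $B$ faithfully, and let $\sigma$ be the resulting representation of $D$. By \eqref{Eq.wander}, $\sigma(q_x)u_x\sigma(q_x)=0$, so $\sigma(q_x)\neq1$. Thus $\sigma$ contains $\pi_x$ for every $x\in X$, and it is faithful.
\end{proof}

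For the rest of this section fix a wandering extension $B$ and work in $B^{**}$. A \emph{generator} is an element of $D$ or one of the $u_x^{\pm1}$.

\subsection{Letters and words}
For each $x\in X$ fix an orthonormal basis $(\xi_{x,j})_{j\in J_x}$ of $H_x$, with $0\in J_x$ and $\xi_{x,0}=\xi_x$. By transitivity choose $d_{x,j}\in D$ with $\pi_x(d_{x,j})\xi_x=\xi_{x,j}$, taking $d_{x,0}=1$. Then $s_{x,j}:=d_{x,j}p_x$ is the element of $z_xD^{**}\cong\cB(H_x)$ given by $(\,\cdot\,|\xi_x)\xi_{x,j}$. The $s_{x,j}$ are partial isometries with pairwise orthogonal ranges, and $\sum_js_{x,j}s_{x,j}^*=z_x$.

A \emph{letter} is a triple $\alpha=(x,j,n)$ with $x\in X$, $j\in J_x$ and $n\in\bZ\setminus\{0\}$. Put
\[
q_\alpha:=q_x,\qquad b_\alpha:=d_{x,j}u_x^n\in B,\qquad t_\alpha:=b_\alpha q_x=s_{x,j}u_x^nq_x.
\]
The last equality holds because $u_x^nq_x=p_xu_x^nq_x$. We have
\begin{equation}\label{Eq.t}
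t_\alpha^*t_\beta=\delta_{\alpha\beta}\,q_\alpha,\qquad
q_yt_\alpha=\begin{cases}0&\text{if $\alpha$ has the form $(y,0,n)$,}\\ t_\alpha&\text{otherwise.}\end{cases}
\end{equation}
The generators act on $t_\alpha$, where $\alpha=(x,j,n)$, as follows:
\begin{equation}\label{Eq.act}
\begin{aligned}
dt_\alpha&=\textstyle\sum_k(\pi_x(d)\xi_{x,j}|\xi_{x,k})\,t_{(x,k,n)}\qquad(d\in D),\\
u_y^{\pm1}t_\alpha&=\begin{cases}
t_{(y,0,\pm1)}t_\alpha&\text{if }(x,j)\neq(y,0),\\
t_{(y,0,n\pm1)}&\text{if $(x,j)=(y,0)$ and $n\pm1\neq0$,}\\
q_\alpha&\text{if $(x,j)=(y,0)$ and $n\pm1=0$.}
\end{cases}
\end{aligned}
\end{equation}
The sum converges in norm, since its coefficients are square-summable and its terms have orthogonal ranges.

A \emph{word} is a nonempty finite sequence $\bar\alpha=\alpha_1\cdots\alpha_m$ of letters such that $q_{\alpha_k}t_{\alpha_{k+1}}=t_{\alpha_{k+1}}$ for $1\leq k<m$. Its length is $|\bar\alpha|:=m$. Put
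\[
q_{\bar\alpha}:=q_{\alpha_m},\qquad b_{\bar\alpha}:=b_{\alpha_1}\cdots b_{\alpha_m}\in B,\qquad t_{\bar\alpha}:=t_{\alpha_1}\cdots t_{\alpha_m}=b_{\bar\alpha}q_{\bar\alpha}.
\]
For a sequence of letters that is not a word, the corresponding product of the $t_\alpha$ is zero. By \eqref{Eq.t}, $t_{\bar\gamma}^*t_{\bar\alpha}$ equals $q_{\bar\gamma}$ if $\bar\alpha=\bar\gamma$, equals $t_{\bar\delta}$ if $\bar\alpha=\bar\gamma\bar\delta$, equals $t_{\bar\delta}^*$ if $\bar\gamma=\bar\alpha\bar\delta$, and is zero otherwise. Hence
\[
f_m:=\sum_{|\bar\alpha|=m}t_{\bar\alpha}t_{\bar\alpha}^*
\]
is a projection, and $f_{m+1}=\sum_\alpha t_\alpha f_mt_\alpha^*$.

\subsection{Representations in which $f_1=1$}

\begin{lem}\label{L.finite}
Let $\bar\alpha$ and $\bar\gamma$ be words of length $m\geq2\ell+1$. The elements $t_{\bar\gamma}^*gt_{\bar\alpha}$, where $g$ ranges over all products of $\ell$ generators, span a finite-dimensional space.
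\end{lem}

\begin{proof}
Let $\bar\alpha'$ be $\bar\alpha$ with its first $\ell$ letters deleted. By \eqref{Eq.act}, applying a generator to $t_{\bar\eta}$, where $|\bar\eta|\geq2$, replaces the first letter of $\bar\eta$ by zero, one or two letters, up to taking closed linear spans. By induction on $\ell$, the element $gt_{\bar\alpha}$ lies in the closed span of the $t_{\bar\beta\bar\alpha'}$, where $\bar\beta\bar\alpha'$ is a word and $0\leq|\bar\beta|\leq2\ell$.

If $\bar\beta\bar\alpha'=\bar\gamma\bar\delta$, then $|\bar\delta|\leq\ell\leq|\bar\alpha'|$, so $\bar\delta$ is a final segment of $\bar\alpha$. Consequently $t_{\bar\gamma}^*gt_{\bar\alpha}$ lies in the span of $q_{\bar\gamma}$, the $t_{\bar\delta}$ for final segments $\bar\delta$ of $\bar\alpha$, and the $t_{\bar\delta}^*$ for final segments $\bar\delta$ of $\bar\gamma$.
\end{proof}

\begin{lem}\label{L.infinite}
If $\psi$ is a pure state of $B$ and $\pi_\psi(f_1)=1$, then $\psi$ is a peak state.
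\end{lem}

\begin{proof}
By induction $\pi_\psi(f_m)=1$ for all $m$. Each $q_{\bar\alpha}$ is the supremum of an increasing net of positive contractions in $D$. So for each $m$ there are a finite set $F$ of words of length $m$ and positive contractions $h_{\bar\alpha}\in D$ with $h_{\bar\alpha}\leq q_{\bar\alpha}$ such that
\[
c_m:=\sum_{\bar\alpha\in F}t_{\bar\alpha}h_{\bar\alpha}t_{\bar\alpha}^*=\sum_{\bar\alpha\in F}b_{\bar\alpha}h_{\bar\alpha}b_{\bar\alpha}^*
\]
satisfies $\psi(c_m)>1-1/m$. The first expression shows that $c_m$ is a positive contraction, and the second that it belongs to $B$.

Let $V_m\subseteq B$ be the span of the elements $c_mgc_m$, where $g$ is a product of at most $(m-1)/2$ generators. By Lemma~\ref{L.finite} it is finite-dimensional. Let $S$ be the countable set consisting of all $c_m$ and a basis of each $V_m$. Suppose that a state $\psi'$ agrees with $\psi$ on $S$. Then $\psi'(c_m)\to1$, so every product $g$ of generators satisfies
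\[
\psi'(g)=\lim_m\psi'(c_mgc_m)=\lim_m\psi(c_mgc_m)=\psi(g).
\]
Thus $\psi'=\psi$, and Lemma~\ref{L.peak} applies.
\end{proof}

\subsection{Representations in which $f_1\neq1$}
Put
\[
e:=1-f_1,\qquad k_x:=1-\sum_{n\in\bZ}u_x^nq_xu_x^{-n}.
\]
The projection $k_x$ commutes with $u_x$, and $k_x\leq p_x$. Since $\sum_{n\neq0}u_x^nq_xu_x^{-n}=p_x-k_x$,
\[
e=(1-z)+\sum_{x,j}s_{x,j}k_xs_{x,j}^*.
\]
The $s_{x,j}$ identify $z_xB^{**}z_x$ with $\cB(H_x)\mathbin{\bar\otimes}p_xB^{**}p_x$. Under this identification $D$ acts as $\pi_x\otimes1$ and $ez_x=1\otimes k_x$. So $e$ commutes with $D$, and $p_xe=k_x$. The von Neumann algebra $N$, with unit $e$, generated by $eD$ and all $u_xk_x$ is therefore
\begin{equation}\label{Eq.N}
N\cong(1-z)D^{**}\oplus\prod_{x\in X}\cB(H_x)\mathbin{\bar\otimes}W^*(u_xk_x).
\end{equation}

\begin{lem}\label{L.corner}
$eB^{**}e=N$. In particular, $k_xB^{**}k_x=W^*(u_xk_x)$.
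\end{lem}

\begin{proof}
Let $L$ be the weak$^*$-closed span of $N$ and the sets $t_{\bar\alpha}N$. We claim that $gL\subseteq L$ for every generator $g$. We have $DN\subseteq N$, and $e=k_y+q_ye$ gives
\[
u_y^{\pm1}e=u_y^{\pm1}k_y+t_{(y,0,\pm1)}e.
\]
So $gN\subseteq L$. By \eqref{Eq.act}, $gt_{\bar\alpha}$ either lies in the closed span of the $t_{\bar\beta}$ or equals some $q_y$. Since $q_yN=(e-k_y)N\subseteq N$, the claim follows.

Therefore $Be\subseteq L$. As $et_{\bar\alpha}=0$ for every word $\bar\alpha$, we get $eBe\subseteq N$.
\end{proof}

\begin{lem}\label{L.vacuum}
Let $\sigma$ be an irreducible representation of $B$ with $\sigma(e)\neq0$. Then exactly one $x\in X$ has $\sigma(k_x)\neq0$, and the vector states of $\sigma$ are peak states.
\end{lem}

\begin{proof}
By Lemma~\ref{L.corner}, $\sigma(N)$ is the algebra of all bounded operators on the range of $\sigma(e)$. Hence $\sigma$ is nonzero on exactly one of the summands in \eqref{Eq.N}. This cannot be $(1-z)D^{**}$, for then $D$ would have an irreducible representation annihilating~$z$. So exactly one $x$ has $\sigma(k_x)\neq0$. Because $k_xB^{**}k_x$ is abelian, $\sigma(k_x)$ has rank one. Its range is spanned by a unit vector $\eta$ with $\sigma(u_x)\eta=\zeta\eta$ for some scalar $\zeta$.

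Let $k:=\one_{\{\zeta\}}(u_x)$. If $\eta'$ is an eigenvector of $u_x$ in any representation, then the orthogonal vectors $u_x^nq_xu_x^{-n}\eta'$ all have the same norm, so they vanish. Thus $k\leq k_x$, and
\[
kB^{**}k=kW^*(u_xk_x)=\bC k.
\]
A state with value $\zeta$ at $u_x$ is supported by $k$, so there is only one such state. By Lemma~\ref{L.peak}, the vector state of $\eta$ is a peak state. The other vector states of $\sigma$ are unitarily equivalent to it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.wander}]
Existence is Lemma~\ref{L.exist}, and (1) follows from Lemmas~\ref{L.infinite} and~\ref{L.vacuum}.

(2) The unitary $u_x$ has a nonzero wandering projection, so its spectrum is the whole circle. Hence some pure state of $B$ has value $1$ at $u_x$. As in the proof of Lemma~\ref{L.vacuum}, its GNS vector lies in the range of $k_x$. By that lemma, distinct $x$ give inequivalent representations.

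(3) Suppose that $D$ is nuclear, and let $c$ be the central support of $e$ in $B^{**}$. By \eqref{Eq.N} and Lemma~\ref{L.corner}, $eB^{**}e$ is injective. Hence so is $cB^{**}$.

In $(1-c)B^{**}$ we have $f_1=1$, so every generator satisfies $g=\sum_\alpha(gt_\alpha)t_\alpha^*$. By \eqref{Eq.t} and \eqref{Eq.act}, this von Neumann algebra is generated by the images of the $t_\alpha$. Put $P_\alpha:=t_\alpha t_\alpha^*$, and $S_{\alpha\beta}:=t_\alpha P_\beta$ for each word $\alpha\beta$ of length two. The $P_\alpha$ are orthogonal projections, $S_{\alpha\beta}^*S_{\alpha\beta}=P_\beta$, and the projections $S_{\alpha\beta}S_{\alpha\beta}^*\leq P_\alpha$ are pairwise orthogonal. So we have a Toeplitz--Cuntz--Krieger family for the graph whose vertices are the letters and whose edges are the words of length two.

The part of this family indexed by a finite subgraph generates a quotient of the Toeplitz algebra of a correspondence over a finite-dimensional abelian algebra \cite{FR}. The Toeplitz algebra of a correspondence over a nuclear algebra is nuclear \cite[Theorem~7.2]{Kat}. Passing to the inductive limit, the whole family generates a nuclear \cstar-algebra, possibly non-unital. Since $t_\alpha=\sum_\beta S_{\alpha\beta}$ in $(1-c)B^{**}$, the image of this algebra is weak$^*$-dense in $(1-c)B^{**}$. Thus $(1-c)B^{**}$ is injective as well, and $B$ is nuclear.
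\end{proof}

\section{A proof of Theorem~\ref{T.A}, part II: Counting}\label{S.count}

\begin{theo}\label{T.main}
Let $\mu$ be an infinite cardinal, and let $D$ be a \cstar-algebra with $\dens D\leq\mu$ and $|\widehat D|\leq\mu$. Let $\lambda_i\geq\mu$, for $i\in I$, be cardinals with $\sum_i\lambda_i=\mu^{\aleph_0}$. Then there is a simple $A\supseteq D$ with $\dens A\leq\mu^{\aleph_0}$ whose irreducible representations can be listed without repetition as $\Pi_i$, for $i\in I$, so that $\dim\Pi_i=\lambda_i$. If $D$ is nuclear, then $A$ can be chosen nuclear.
\end{theo}

\begin{proof}
Let $\Omega$ be the one-point compactification of the discrete space $\mu$, and let $D':=D\otimes C(\Omega)$. Then $\dens D'=|\widehat{D'}|=\mu$, and $D'$ contains nonzero orthogonal central projections $g_\gamma$, for $\gamma<\mu$. Let $B$ be a simple wandering extension of $D'$. We have $\dens B\leq\mu$, and no representation of $B$ annihilates any $g_\gamma$. So every irreducible representation of $B$ has dimension exactly $\mu$.

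We claim that $|\widehat B|=\mu^{\aleph_0}$. By Theorem~\ref{T.wander}, every pure state is determined by an element that peaks at it, and
\[
\mu\leq|\widehat B|\leq|B|\leq\mu^{\aleph_0}.
\]
For each $\gamma$ choose $x$ in the transversal for $D'$ with $x(g_\gamma)=1$, and write $u_\gamma:=u_x$. Then
\[
u_\gamma(1-g_\gamma)u_\gamma^*\leq u_xq_xu_x^*\leq p_x\leq g_\gamma.
\]
So if $s\colon\bN\to\mu$ has no two equal consecutive values, the nonzero projections
\[
\Ad(u_{s(0)}\cdots u_{s(n-1)})(g_{s(n)}),\qquad n\in\bN,
\]
decrease. Some pure state of $B$ has value $1$ on all of them. For distinct $s$ these projections are eventually orthogonal, so the states are given by orthogonal vectors in the direct sum of all elements of $\widehat B$. This shows that $\mu\cdot|\widehat B|\geq\mu^{\aleph_0}$. Since $|\widehat B|\geq\mu$, the claim follows.

Partition a transversal for $B$ into sets $X_i$ of cardinality $\lambda_i$, and apply Theorem~\ref{T.glue}. Then $\dim\Pi_i=\mu\cdot\lambda_i=\lambda_i$. If $D$ is nuclear, then so are $D'$, $B$ and $A$.
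\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.A}]
Assume (1), and apply Theorem~\ref{T.main} with $\mu=\lambda$, $I=\kappa$ and all $\lambda_i=\lambda$. The resulting algebra has an irreducible representation of dimension $\lambda$, so its density character is exactly $\lambda$.

Assume (2). Clearly $\dens D\leq\lambda$. The direct sum of the irreducible representations of $A$ has dimension at most $\kappa\cdot\lambda=\lambda$. Its restriction to $D$ contains every irreducible representation of $D$, and inequivalent ones act on orthogonal subspaces. Hence $|\widehat D|\leq\lambda$.

Finally, let $D$ be the unitization of an arbitrary nonzero \cstar-algebra, and let $\theta:=\dens D$. Then $D$ has at most $2^\theta$ states, so (1) holds with $\lambda=2^\theta$. Take $\kappa=1$. The algebra $A$ is unital and infinite-dimensional, so it is not an algebra of compact operators.
\end{proof}

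\begin{proof}[Proof of Theorem~\ref{T.B}]
If $n=0$, then Lemma~\ref{L.lower} forces $m=\kc$. Conversely, suppose that $n\geq1$ or $m=\kc$. Every nonempty metrizable Choquet simplex is the trace simplex of a separable, simple, infinite-dimensional AF algebra $B$ \cite{BlaAF}. By Glimm's theorem, a transversal for $B$ has cardinality $\kc$. Partition it into $m$ singletons and $n$ sets of cardinality $\kc$, and apply Lemma~\ref{L.peak} and Theorem~\ref{T.glue}. The singletons give representations of dimension $\aleph_0$, and the other pieces give representations of dimension $\kc$. The algebra $A$ is nuclear, has the same trace simplex as $B$, and satisfies $\dens A\leq\kc$.

The GNS representation of a tracial state of $B$ annihilates $z$. By Theorem~\ref{T.glue}(4) it extends to a representation of $A$ on the same separable space, and this extension is faithful because $A$ is simple.
\end{proof}

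\section{A proof of Theorem~\ref{T.C}}

The first assertion is Theorem~\ref{T.main} with $D=\bC$, $\mu=\lambda$ and $|I|=1$. For the converse, let $A$ be a unital counterexample acting irreducibly on a space $H$ of dimension $\lambda$. Then $A$ is simple and infinite-dimensional, and every pure state of $A$ is a vector state on $H$.

Say that a set of positive contractions \emph{isolates} a state if this is the only state with value $1$ on the whole set. A pure state $\varphi$ is isolated by the elements $1-rr^*$, where $r\in R_\varphi$ and $\|r\|\leq1$. Let $\chi$ be the least infinite cardinal such that $\varphi$ is isolated by a set of size at most $\chi$. All pure states are unitarily equivalent, so $\chi$ does not depend on $\varphi$. The next lemma adapts the \v Cech--Posp\'\i\v sil argument for compact spaces.

\begin{lem}\label{L.CP}
$2^\chi\leq\lambda$.
\end{lem}

\begin{proof}
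If $\chi=\aleph_0$, use Lemma~\ref{L.lower}. Suppose that $\chi$ is uncountable. By recursion we choose positive contractions $a_s$, for $s\in2^{<\chi}$, such that for every $s\in2^{\leq\chi}$ the space
\[
H_s:=\{\xi\in H:a_{s\restriction\beta}\,\xi=s(\beta)\xi\text{ for all }\beta\in\operatorname{dom}s\}
\]
is nonzero. The states with value $s(\beta)$ at each $a_{s\restriction\beta}$ form a closed face, and its extreme points are the vector states of the unit vectors in $H_s$. By compactness, $H_s$ is nonzero at limit stages.

Let $s\in2^{<\chi}$. If $H_s$ were one-dimensional, the face would be a single state, isolated by fewer than $\chi$ elements of the form $a_{s\restriction\beta}$ or $1-a_{s\restriction\beta}$. So there are orthonormal $\xi_0,\xi_1\in H_s$. By transitivity, choose $a_s$ with $a_s\xi_0=0$ and $a_s\xi_1=\xi_1$. This completes the recursion. The spaces $H_s$, for $s\in2^\chi$, are pairwise orthogonal.
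\end{proof}

\begin{lem}\label{L.avoid}
Let $P$ be a projection on $H$ of infinite rank $\nu$, where $\nu^\chi<\lambda$. Every nonzero hereditary subalgebra $E$ of $A$ contains a nonzero hereditary subalgebra $E'$ such that $\|[E']P\|\leq1/2$ on $H$.
\end{lem}

\begin{proof}
Suppose not. Since $A$ is simple and unital, $1$ is a finite sum of elements of $AEA$. So $[E]H$ has dimension $\lambda$. Fix an orthonormal basis of this space, and a dense subset $Z$ of the unit sphere of $PH$ with $|Z|=\nu$. Fix also an ultrafilter $\mathcal U$ on the set of nonempty finite subsets $F$ of $\chi$ that contains $\{F:\beta\in F\}$ for every $\beta<\chi$.

Consider a basis vector $\xi$. Let $p_\xi\in A^{**}$ be the support of its vector state, and let $\{a_\beta:\beta<\chi\}$ isolate this state. Write $a_F:=|F|^{-1}\sum_{\beta\in F}a_\beta$. By Lemma~\ref{L.move}(1), there are nonzero hereditary $E_F\subseteq E$ with $\|[E_F](1-a_F)\|\leq|F|^{-2}$. For $\beta\in F$ we have $(1-a_\beta)^2\leq|F|(1-a_F)$, and therefore $\|[E_F](1-a_\beta)\|\leq|F|^{-1/2}$. By our assumption there are $\eta_F\in Z$ with $\|[E_F]\eta_F\|>1/2$. Let $\omega$ be the weak$^*$-limit along $\mathcal U$ of the vector states of the $\eta_F$.

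For fixed $G$ and $n$, we have $\lim_{\mathcal U}\|[E_F](1-a_G^n)\|=0$. Hence
\[
\omega(a_G^{2n})=\lim_{\mathcal U}\|a_G^n\eta_F\|^2\geq\lim_{\mathcal U}\|[E_F]a_G^n\eta_F\|^2\geq1/4.
\]
Letting $n\to\infty$ gives $\omega(\one_{\{1\}}(a_G))\geq1/4$. These projections decrease to $p_\xi$ as $G$ increases, so $\omega(p_\xi)\geq1/4$.

The state $\omega$ depends only on the family $(\eta_F)_F$, and the $p_\xi$ are pairwise orthogonal. So at most four basis vectors give the same family. There are $\nu^\chi$ families, whence $\lambda\leq\nu^\chi$, a contradiction.
\end{proof}

\begin{prop}\label{P.cf}
If $\cf\lambda=\aleph_0$, then $2^\chi<\lambda$ and $\nu^\chi\geq\lambda$ for some infinite $\nu<\lambda$.
\end{prop}

\begin{proof}
The first inequality follows from Lemma~\ref{L.CP} and K\"onig's theorem. Suppose that $\nu^\chi<\lambda$ for all $\nu<\lambda$. Choose projections $P_n$ on $H$, of infinite rank less than $\lambda$, that increase to $1$.

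By Lemma~\ref{L.avoid} we can choose nonzero hereditary subalgebras $E_n$ with $\|[E_n]P_n\|\leq1/2$, and positive contractions $c_n\in E_n$ of norm one, such that $c_n$ acts as a unit on $E_{n+1}$. Indeed, given $E_n$, take a positive $b\in E_n$ of norm one, put $c_n:=\min(2b,1)$, and find $E_{n+1}$ inside the hereditary subalgebra generated by $(b-1/2)_+$.

Since $c_nc_{n+1}=c_{n+1}$, some pure state has value $1$ at every $c_n$. It is given by a unit vector $\xi\in H$, and $[E_n]\xi=\xi$ for all $n$. Then $\|P_n\xi\|\leq1/2$ for all $n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.C}]
If $2^\chi<\aleph_\omega$, then Hausdorff's formula gives $\aleph_n^\chi=\aleph_n\cdot2^\chi<\aleph_\omega$ for all $n$. If $\lambda$ is a strong limit, then $\nu^\chi<\lambda$ for all $\nu,\chi<\lambda$. So Proposition~\ref{P.cf} excludes $\aleph_\omega$ and all strong limits of countable cofinality.

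Assume \SCH. By \cite[Theorem~5.22]{Jech}, $\nu^\chi\leq\max(2^\chi,\nu^+)$ for all infinite $\nu$ and $\chi$, and every cardinal $\theta\geq\kc$ of uncountable cofinality satisfies $\theta^{\aleph_0}=\theta$. The first fact and Proposition~\ref{P.cf} show that $\cf\lambda>\aleph_0$. Since $\lambda\geq\kc$, the second gives $\lambda^{\aleph_0}=\lambda$.
\end{proof}

\section{A proof of Theorem~\ref{T.D}}

As in \cite{FH}, we diagonalize against all potential outer automorphisms and anti-automorphisms. No guessing principle is needed, because each of them is determined by its restriction to one fixed separable subalgebra, so that there are only $\kc$ candidates.

A \emph{symmetry} of a \cstar-algebra is a linear or conjugate-linear bijection that preserves products and adjoints. Anti-automorphisms correspond to conjugate-linear symmetries by composition with the adjoint. A symmetry is \emph{outer} if it is not an inner automorphism. Symmetries act on pure states and preserve unitary equivalence. We use the following result of Farah and Hirshberg \cite[Lemma~2.4]{FH}. The pairwise inequivalence is established in its proof.

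\begin{lem}\label{L.FH}
Let $\Theta$ be an outer symmetry of a separable, simple, unital, non-type~I \cstar-algebra. Then there are $\kc$ pairwise inequivalent pure states, each of which is inequivalent to its image under $\Theta$.\qed
\end{lem}

Let $C$ be the CAR algebra and $o$ a pure product state. Fix a strictly decreasing sequence of projections $g_n\in C$, with $g_0=1$ and infimum $p_o$. Then $a:=\sum_{n\geq1}2^{-n}g_n$ peaks at $o$. By \eqref{Eq.Dini}, $\bigcup_n(1-g_n)C$ is dense in $R_o$. It follows that
\[
s:=\sum_{n\geq0}(-1)^n(g_n-g_{n+1})\in C^{**}
\]
is a link from $o$ to itself.

Let $X\cup\{o\}$ be a transversal for $C$, with $o\notin X$. For each $x\in X$ fix a link $w_x$ from $o$ to $x$. Then $w_xs$ is another such link. In $M:=(1-z)C^{**}$, which contains a copy of $C$, consider the unitaries
\[
v_x^0:=(1-z)w_x,\qquad v_x^1:=(1-z)w_xs.
\]
The element $a_x:=1-w_x(1-a)w_x^*$ belongs to $C$, since $w_x(1-a)^{1/2}\in R_x$. It peaks at $x$, and in $M$ it equals $v_x^0a(v_x^0)^*$.

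For $Y\subseteq X$ and $\e\colon Y\to\{0,1\}$, let
\[
A_\e:=\mathrm C^*(C,v_x^{\e(x)}:x\in Y)\subseteq M.
\]
By Theorem~\ref{T.glue}(3) and (4), this is a copy of the algebra given by that theorem for the partition into $Y\cup\{o\}$ and singletons. We denote pure states of $C$ and their unique extensions to $A_\e$ by the same letters.

A symmetry of $A_\e$ extends to $A_\e^{**}$ and fixes $z$, which is the supremum of the minimal projections. So it extends to a normal symmetry of $M$. In particular, it is determined by its restriction to $C$.

Call $(\e,\Theta)$ a \emph{candidate} if $\e$ has a countable domain $Y$, $\Theta$ is an outer symmetry of $A_\e$, and $\Theta(a)$ peaks at $o$. Such a $\Theta$ fixes the class of $o$. Hence it permutes the other classes of pure states of $A_\e$, which are indexed by $X\setminus Y$. By Lemma~\ref{L.FH} this permutation moves $\kc$ points.

\begin{lem}\label{L.kill}
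Let $(\e,\Theta)$ be a candidate whose permutation sends $x$ to $y$. There is $j\in\{0,1\}$ such that $\Theta(v_x^0)\notin A_{\e'}$ whenever $\e'\colon X\to\{0,1\}$ extends $\e$ and $\e'(y)=j$.
\end{lem}

\begin{proof}
Choose a unitary $u\in A_\e$ such that $u\Theta(a_x)u^*$ peaks at $y$ in $A_\e$, and put $v:=u\Theta(v_x^0)\in M$. Then $v\Theta(a)v^*=u\Theta(a_x)u^*$.

Suppose that $\e'\supseteq\e$, $\e'(y)=j$, and $\Theta(v_x^0)\in A_{\e'}$, so that $v\in A_{\e'}$. By uniqueness of extensions, $\Theta(a)$ peaks at $o$ and $v\Theta(a)v^*$ peaks at $y$ in $A_{\e'}$ as well. Regard $v$ and $v_y^j$ as elements of $A_{\e'}\subseteq A_{\e'}^{**}$. Both conjugate the minimal projection $p_o$ to $p_y$, so $(v-\zeta_jv_y^j)p_o=0$ for a scalar $\zeta_j$ of modulus one. By \eqref{Eq.Dini},
\[
\|(v-\zeta_jv_y^j)g_n\|\to0.
\]
This is a statement about $M$ that does not mention $\e'$. If it held for both values of $j$, then $\|(\zeta_0-\zeta_1s)g_n\|\to0$ in $M$. But $g_n$ dominates nonzero projections of $C$ on which $s=1$ and on which $s=-1$. So this norm is at least $\max|\zeta_0\pm\zeta_1|\geq\sqrt2$, a contradiction.
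\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.D}]
There are $\kc$ functions $\e$ with countable domain, and each of the separable algebras $A_\e$ has at most $\kc$ symmetries. So we can list the candidates as $(\e_\alpha,\Theta_\alpha)$, for $\alpha<\theta$, with $\theta\leq\kc$. By recursion choose $x_\alpha\neq y_\alpha$, both different from all points chosen earlier, such that the permutation of the $\alpha$th candidate sends $x_\alpha$ to $y_\alpha$. This is possible because fewer than $\kc$ points have been used. Let $j_\alpha$ be given by Lemma~\ref{L.kill}. Define $\e\colon X\to\{0,1\}$ by $\e(y_\alpha):=j_\alpha$, and $\e:=0$ elsewhere. By Theorem~\ref{T.glue}, $A:=A_\e$ is a nuclear, unital counterexample to Naimark's problem.

Suppose that $\Theta$ is an outer symmetry of $A$. All pure states of $A$ are equivalent, so after composing with an inner automorphism we may assume that $\Theta(a)$ peaks at $o$. Closing off under $\Theta$ and $\Theta^{-1}$, we find a countable $Y\subseteq X$ such that $\Theta$ maps $A_{\e\restriction Y}$ onto itself. This restriction of $\Theta$ is outer, since $\Theta$ is determined on $C$. It therefore forms, with $\e\restriction Y$, a candidate $(\e_\alpha,\Theta_\alpha)$, and $\Theta$ and $\Theta_\alpha$ have the same extension to $M$. Now $\e(x_\alpha)=0$, so $v_{x_\alpha}^0\in A$ and $\Theta_\alpha(v_{x_\alpha}^0)\in A$. This contradicts the choice of $j_\alpha$.
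\end{proof}

\section{Concluding Remarks}

The converse in Theorem~\ref{T.C} is not proved here in \ZFC{} alone. Since the failure of \SCH{} has large cardinal strength, a negative answer to the following question would require large cardinals.

\begin{quest}
Does \ZFC{} prove that the dimension $\lambda$ of the irreducible representation of a unital counterexample satisfies $\lambda^{\aleph_0}=\lambda$?
\end{quest}

Unitality is needed here, since tensoring a counterexample of dimension $\kc$ with the compact operators on $\ell_2(\lambda)$ realizes every $\lambda\geq\kc$. As for density characters, a counterexample of dimension $\lambda$ satisfies $\lambda\leq\dens A\leq2^\lambda$. Under the Generalized Continuum Hypothesis, Theorems~\ref{T.A} and~\ref{T.C} therefore show that the density characters of unital counterexamples are exactly the cardinals of uncountable cofinality.

One feature of the constructions from diamond principles is not recovered by our method. The algebras of \cite[Theorem~1.2]{FH} and \cite[Theorem~7.1]{CF} can be taken to be inductive limits of copies of the CAR algebra. We obtain nuclearity, but no approximation by finite-dimensional subalgebras.

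\begin{quest}
Does \ZFC{} prove that some counterexample to Naimark's problem is an inductive limit of copies of the CAR algebra?
\end{quest}

\begin{thebibliography}{99}

\bibitem{AWW} C. Akemann, S. Wassermann, and N. Weaver, \emph{Pure states on free group \cstar-algebras}, Glasg. Math. J. \textbf{52} (2010), 151--154.

\bibitem{AW} C. Akemann and N. Weaver, \emph{Consistency of a counterexample to Naimark's problem}, Proc. Natl. Acad. Sci. USA \textbf{101} (2004), 7522--7525.

\bibitem{BlaAF} B. Blackadar, \emph{Traces on simple AF \cstar-algebras}, J. Funct. Anal. \textbf{38} (1980), 156--168.

\bibitem{Bla} B. Blackadar, \emph{Operator algebras}, Encyclopaedia Math. Sci., vol. 122, Springer, 2006.

\bibitem{CF} D. Calder\'on and I. Farah, \emph{Can you take Akemann--Weaver's $\diamondsuit_{\aleph_1}$ away?}, J. Funct. Anal. \textbf{285} (2023), 110017.

\bibitem{CT} R. Clou\^atre and I. Thompson, \emph{Minimal boundaries for operator algebras}, arXiv:2208.05919.

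\bibitem{FH} I. Farah and I. Hirshberg, \emph{Simple nuclear \cstar-algebras not isomorphic to their opposites}, Proc. Natl. Acad. Sci. USA \textbf{114} (2017), 6244--6249; arXiv:1612.01170.

\bibitem{FR} N. J. Fowler and I. Raeburn, \emph{The Toeplitz algebra of a Hilbert bimodule}, Indiana Univ. Math. J. \textbf{48} (1999), 155--181.

\bibitem{Glimm} J. Glimm, \emph{Type I \cstar-algebras}, Ann. of Math. (2) \textbf{73} (1961), 572--612.

\bibitem{Jech} T. Jech, \emph{Set theory}, third millennium ed., Springer, 2003.

\bibitem{Kat} T. Katsura, \emph{On \cstar-algebras associated with \cstar-correspondences}, J. Funct. Anal. \textbf{217} (2004), 366--401.

\bibitem{KOS} A. Kishimoto, N. Ozawa, and S. Sakai, \emph{Homogeneity of the pure state space of a separable \cstar-algebra}, Canad. Math. Bull. \textbf{46} (2003), 365--372.

\bibitem{OAI} OpenAI, \emph{A counterexample to Naimark's problem in ZFC}, preprint dated 24 September 2026, \texttt{github.com/openai/math}.

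\bibitem{Ped} G. K. Pedersen, \emph{\cstar-algebras and their automorphism groups}, Academic Press, 1979.

\bibitem{PZ} C. Peligrad and L. Zsid\'o, \emph{Open projections of \cstar-algebras: comparison and regularity}, Operator theoretical methods (Timi\c soara, 1998), Theta, Bucharest, 2000, 285--300.

\bibitem{Tan} R. Tanaka, \emph{A separably representable counterexample to Naimark's problem in ZFC}, arXiv:2609.26930.

\bibitem{Vac} A. Vaccaro, \emph{Trace spaces of counterexamples to Naimark's problem}, J. Funct. Anal. \textbf{275} (2018), 2794--2816; corrigendum, 2020.

\end{thebibliography}

\end{document}
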